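\documentclass[secthm]{elsart}
\usepackage{times}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand\op{\operatorname}
\newcommand\maxim{\mathfrak m}
\newcommand\nn{\mathfrak n}
\newcommand\pr{\mathfrak p}
\newcommand\qq{\mathfrak q}
\newcommand\tensor{\otimes}
\newcommand\iso{\cong}
\newcommand\tor[4]{\operatorname{Tor}^{#1}_{#2}(#3,#4)}
\newcommand\ext[4]{\operatorname{Ext}_{#1}^{#2}(#3,#4)}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\RHom{\operatorname{RHom}}
\newcommand\OO{\mathcal O}
\newcommand\CM{Cohen-Macaulay}

\begin{document}

\begin{frontmatter}
\title{On modules of finite length and finite Gorenstein dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every characteristic, we construct a three-dimensional normal isolated singularity which is not \CM, but which has non-zero modules of finite length of finite G-dimension and of finite Gorenstein injective dimension. Hence the Gorenstein versions of the New Intersection Theorem and of Bass's conjecture are false. Moreover, every complete local ring, once thickened by an ideal of finite length, has a quasi-complete intersection ideal of grade zero which is primary to the maximal ideal. We also show that a module $M$ of finite length with $\tor R1{R^+}M=0$ can have infinite projective dimension.
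\end{abstract}
\end{frontmatter}

\section{Introduction}

Recall that a Noetherian local ring $(R,\maxim,k)$ is \CM\ as soon as it admits a non-zero module of finite length and finite projective dimension, or a non-zero finitely generated module of finite injective dimension. The second statement was Bass's conjecture, and both follow from the New Intersection Theorem \cite{PS,Rob}. For an excellent domain of positive characteristic, the absolute integral closure $R^+$ explains why. It is a big \CM\ algebra by \cite{HH}, so that a finite free complex with homology of finite length, if shorter than $\dim R$, would become exact after tensoring with $R^+$. In \cite{Sch}, Schoutens imposed the finiteness condition on $R^+$ itself. He showed that if $\tor R1{R^+}k=0$, then $R$ is \CM, and even regular if its singularity is isolated; the last restriction was removed in \cite{Ab} (see also \cite{AL,BIM}). He also asked whether one vanishing Betti number of an arbitrary big \CM\ algebra forces $R$ to be \CM. It does, as we recall in Proposition~\ref{P:big}.

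It has long been asked whether this principle extends to the \emph{G-dimension} of Auslander and Bridger \cite{AB} and the \emph{Gorenstein injective dimension} of Enochs and Jenda \cite{EJ}, which refine projective and injective dimension and share most of their properties. Must $R$ be \CM\ if it has a non-zero module of finite length and finite G-dimension? Must it be \CM\ if it has a non-zero finitely generated module of finite Gorenstein injective dimension? These questions are raised by Christensen \cite{Chr} and Takahashi \cite{Tak1,Tak2}, and are surveyed in \cite{CFH}. The second has a positive answer when the module has dimension $\dim R$ (\cite{Tak2,Yas}) or is cyclic (\cite{FF}). An approach to the first through big \CM\ modules is developed in \cite{DMTT}, where the quasi-Buchsbaum case is also settled. Our main result answers both questions negatively, even for normal isolated singularities.

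\begin{thm}\label{T:main}
Over any algebraically closed field $k$, there is a three-dimensional normal local domain $R$, essentially of finite type and with an isolated singularity, which is not \CM\ and which has a quotient
$$
S\iso k[x_1,x_2,x_3]/(x_1,x_2,x_3)^6
$$
of finite G-dimension over $R$. The Matlis dual of $S$ is an $R$-module of finite length and finite Gorenstein injective dimension.
\end{thm}

If nilpotents are allowed, then the existence of such modules says nothing at all about the punctured spectrum. An ideal $I$ is called a \emph{quasi-complete intersection} if its first Koszul homology is free over $R/I$ and its whole Koszul homology is the exterior algebra on this module. For such ideals, Avramov, Henriques and \c Sega \cite{AHS} left open whether grade and height agree, and whether the \CM\ property descends from $R/I$ to $R$. The next theorem shows that neither is the case. It applies in particular to every complete local ring $A$.

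\begin{thm}\label{T:qci}
Let $A$ be a non-zero homomorphic image of a regular local ring. There is a surjection $(R,\maxim)\to A$ of Noetherian local rings with kernel of finite length, and an $\maxim$-primary quasi-complete intersection ideal $I$ of $R$, such that $R/I$ has G-dimension zero. In particular, $I$ has grade zero and height $\dim A$.
\end{thm}

The tool behind Theorem~\ref{T:qci} also shows that the residue field in Schoutens's theorem cannot be replaced by an arbitrary module of finite length.

\begin{thm}\label{T:plus}
Let $k$ be a perfect field of characteristic $p>0$, let $d\geq3$, and let $R$ be the $d$-th Veronese subring of $k[[x_1,\dots,x_d]]$. For each $i\geq1$, there is an $R$-module $M$ of finite length and infinite projective dimension such that
$$
\tor Rj{R^+}M=0=\tor Rj{R^{1/p^e}}M
$$
for all $e\geq0$ and all $j$ with $i\leq j\leq i+d-3$.
\end{thm}

Thus a Frobenius Betti number of a module of finite length and infinite projective dimension can vanish in any prescribed positive degree. This answers a question from \cite{DHN}. Earlier examples in which Frobenius is not rigid are in \cite{DLM}.

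The idea in the first two theorems is to start from a Gorenstein ring $Q$, over which every finitely generated module has finite G-dimension, and to transport a regular quotient $N$ of $Q$ to a finite $Q$-algebra $R$ of finite projective dimension. If $R\tensor_QN$ has finite length while $\dim R+\dim N>\dim Q$, and if the higher Tor's vanish, then $R$ is the desired ring. Such a pair violates the dimension inequality conjectured by Peskine and Szpiro, which Ma \cite{Ma} has recently disproved. We need a violation in which the base is Gorenstein, the module of finite projective dimension is a ring, and the pair is Tor-independent; we do not use Ma's examples. For Theorem~\ref{T:main}, we lift the resolution of $S$ to the cone over $\mathbb P^2\times\mathbb P^2$ by twisting it with a matrix factorization of a conic. A Bertini argument in the spirit of \cite{EG} then produces a normal domain. For the other two theorems, we use Thomason's extension theorem for perfect complexes, in the manner of Roberts and Srinivas \cite{RS}, together with a device for turning the resulting modules into rings. These general tools occupy Section~\ref{s:tools}.

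\section{Finite projective dimension and base change}\label{s:tools}

All local rings are Noetherian and complexes are indexed homologically. We begin with the positive answer to Schoutens's question. It is essentially contained in the rigidity results of \cite{CIM,BIM}, and we include a direct proof for comparison with what follows.

\begin{prop}\label{P:big}
Let $(R,\maxim,k)$ be a local ring and $B$ a big \CM\ $R$-module. If $\tor RjBk=0$ for some $j\geq1$, then $R$ is \CM.
\end{prop}
\begin{pf}
Let $\mathbf x$ be a system of parameters which is $B$-regular, and write $\mathbf x^n$ for the sequence of $n$-th powers. The higher Koszul homology of $\mathbf x^n$ vanishes on $B$ and is pro-zero on $R$. Hence the inverse system $\tor R{j+1}B{R/\mathbf x^nR}$ is pro-zero. Each of its terms maps onto $\tor R{j+1}Bk$, because $\tor RjB-$ vanishes on modules of finite length. So $\tor R{j+1}Bk=0$. By induction, and since $B\neq\maxim B$, there is a largest $q$ with $\tor RqBk\neq0$.

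Let $H_t$ be the highest non-zero Koszul homology module of $\mathbf x$ on $R$. The spectral sequence $\tor RaB{H_b(\mathbf x;R)}\Rightarrow H_{a+b}(\mathbf x;B)$ gives $H_{q+t}(\mathbf x;B)\iso\tor RqB{H_t}$. This module contains $\tor RqBk$, since $\tor RqB-$ is left exact on modules of finite length. Therefore $q+t=0$, and $\mathbf x$ is $R$-regular.
\qed\end{pf}

Write $(-)^*$ for the dual with respect to the base ring. A complex $T$ of finitely generated free modules is \emph{totally acyclic} if $T$ and $T^*$ are exact. The cokernels of the differentials of such complexes are the \emph{totally reflexive} modules. A finitely generated module has G-dimension at most $g$ if it has a totally reflexive $g$-th syzygy. Over a Gorenstein local ring, the totally reflexive modules are the maximal \CM\ modules. Dually, a module is \emph{Gorenstein injective} if it is the kernel of a differential in an exact complex of injective modules which stays exact under $\Hom(W,-)$ for every injective module $W$. Gorenstein injective dimension is measured by right resolutions by such modules.

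An exact complex of free modules stays exact when tensored with a module of finite projective dimension, by induction on that dimension. In particular,
\begin{equation}\label{eq:ind}
\tor QjXY=0\qquad(j\geq1)
\end{equation}
whenever $X$ is totally reflexive over $Q$ and $\op{pd}_QY<\infty$.

\begin{lem}\label{L:bc}
Let $Q$ be a Gorenstein local ring, $N$ a regular quotient of $Q$, and $g=\dim Q-\dim N$. Let $R$ be a finite local $Q$-algebra such that $\op{pd}_QR<\infty$ and $\tor QjNR=0$ for all $j\geq1$. Put $S=N\tensor_QR$. Then $S$ has G-dimension at most $g$ over $R$, the module $\ext RgSR$ is isomorphic to $S$, and $\ext RjSR=0$ for $j\neq g$.

If $S$ has finite length, then $\op{depth}R=g$, and the Matlis dual of $S$ has finite Gorenstein injective dimension over $R$.
\end{lem}
\begin{pf}
A $g$-th syzygy $X$ of $N$ over $Q$ is maximal \CM, and so is a cokernel in a totally acyclic complex $T$. The complex $T_R=T\tensor_QR$ and its $R$-dual $T^*\tensor_QR$ are exact. So $X\tensor_QR$ is totally reflexive over $R$, and by the vanishing of Tor it is a $g$-th syzygy of $S$. As $\op{pd}_QR$ is finite and $Q$ and $N$ are Gorenstein, we also have
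$$
\RHom_R(S,R)\simeq\RHom_Q(N,Q)\tensor^{\mathrm L}_QR\simeq N[-g]\tensor_Q^{\mathrm L}R\simeq S[-g].
$$
If $S$ has finite length, this shows that $\op{depth}R=g$.

Let $(-)^\vee$ denote Matlis duality over $R$. Then $T_R^\vee$ is an exact complex of injective modules. For $W$ injective, the complex
$$
\Hom_R(W,T_R^\vee)\iso(T_R\tensor_RW)^\vee\iso\Hom_R(T_R^*,W)^\vee
$$
is exact as well. Hence $(X\tensor_QR)^\vee$ is Gorenstein injective, and it is a $g$-th cosyzygy of $S^\vee$.
\qed\end{pf}

For the rest of this section, $(Q,\nn)$ is a Gorenstein local ring of positive dimension with punctured spectrum $U$. Let $K_0(U)$ be the Grothendieck group of perfect complexes on $U$. Call a finitely generated $Q$-module $X$ \emph{extendable} if $X_\pr$ has finite projective dimension for all $\pr\in U$, and the class of $X|_U$ in $K_0(U)$ is an integer multiple of $[\OO_U]$. We will use the theorem of Thomason and Trobaugh \cite[5.2.2]{TT}: a perfect complex on $U$ is isomorphic, in the derived category, to the restriction of a perfect complex of $Q$-modules if, and only if, its class lies in the image of $K_0(Q)$. The following consequence is a variant of an argument in \cite{RS}.

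\begin{prop}\label{P:mod}
If $X$ is extendable, then there is an exact sequence
$$
0\to H\to M\to X\to0
$$
in which $H$ has finite length and $\op{pd}_QM<\infty$.
\end{prop}
\begin{pf}
Let $\qq_n$ be generated by the $n$-th powers of a fixed system of parameters. The modules $\qq_n$ and $Q/\qq_n$ have finite projective dimension. Call a morphism $P\to X$ in the derived category a \emph{model} if $P$ is perfect and its cone $C$ has homology of finite length. By \cite{TT}, there is a perfect complex $P$ with $P|_U\simeq X|_U$. Since
$$
\Hom_{D(U)}(P|_U,X|_U)=\varinjlim\Hom_{D(Q)}(\qq_n\tensor^{\mathrm L}P,X),
$$
models exist. It suffices to find one for which $C$ has homology only in degree one, for then $P$ is the required module $M$.

Suppose that the lowest non-zero homology of $C$ lies in degree $i\leq0$. As $C$ is supported at $\nn$, we have $H_i(C)=\varinjlim\Hom_{D(Q)}((Q/\qq_n)[i],C)$. So for a suitable $L=(Q/\qq_n)^r$, some morphism $L[i]\to C$ is surjective on $H_i$. Its cone $C'$ has no homology in degrees $\leq i$. The fiber $P'$ of $X\to C'$ lies in a triangle $P\to P'\to L[i]$, so it is again a model. Repeating this, we may assume that $H_j(C)=0$ for $j\leq0$.

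Suppose next that the highest non-zero homology of $C$ lies in degree $i\geq2$. Let $E=\varinjlim Q/\qq_n$ be the injective hull of the residue field. An embedding $H_i(C)\subset E^r$ is induced by a morphism $C\to E^r[i]$, and the composite $X\to E^r[i]$ is zero. Both $X$ and $C$ are bounded with finitely generated homology. Hence, for $n$ large and $L=(Q/\qq_n)^r$, our morphism factors through a morphism $C\to L[i]$ whose composite with $X\to C$ is still zero. Let $C'$ be the fiber of $C\to L[i]$; its homology lies in degrees $1,\dots,i-1$. Lift $X\to C$ to $X\to C'$. The fiber $P'$ of this lift lies in a triangle $P'\to P\to L[i-1]$, so it is a model. After finitely many such steps we are done.
\qed\end{pf}

\begin{thm}\label{T:alg}
Let $A=Q/J$ be a non-zero extendable quotient of $Q$. Then there is a surjection $R\to A$ of finite local $Q$-algebras, with kernel of finite length, such that $\op{pd}_QR<\infty$.
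\end{thm}
\begin{pf}
We induct on $\dim A$. If $A$ is Artinian, take $R=Q/\qq$ for a parameter ideal $\qq\subset J$.

Assume $\dim A>0$, and let $J'$ be the saturation of $J$ with respect to $\nn$. By Proposition~\ref{P:mod}, there is an exact sequence
$$
0\to H\to M\to Q/J'\to0
$$
with $\op{pd}_QM<\infty$ and $\nn^lH=0$ for some $l$. Choose $m\in M$ lifting $1$. Then $J'm\subset H$, and
\begin{equation}\label{eq:M}
M\iso(Q\oplus H)/\{(a,-am)\mid a\in J'\}.
\end{equation}
Choose $s\in\nn$ regular on $Q$ and on $Q/J'$. After replacing $s$ by a power, we have $sJ'\subset J$, and therefore $(J:s)=J'$.

Define $\theta\colon sJ'\to H$ by $\theta(sa)=am$. By the Artin-Rees Lemma, there is an $e\geq l$ with $\nn^eJ\cap sJ'\subset\nn^lsJ'$. So $\theta$ extends to the ideal $K=sJ'+\nn^eJ\subset J$ by setting it equal to zero on $\nn^eJ$. We may have chosen $s$ in $\nn^l$, so that $KH=0$. It follows that
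$$
\Gamma=\{(c,-\theta(c))\mid c\in K\}
$$
is an ideal in the trivial extension $Q\ltimes H$. Put $B=(Q\ltimes H)/\Gamma$. This is a finite local $Q$-algebra mapping onto $A$. The kernel is an extension of $J/K$ by $H$, and so has finite length.

The ring $B$ also maps onto $A_1=Q/(sQ+\nn^eJ)$. The kernel of this map is the image of
$$
Q\oplus H\to B,\qquad(a,h)\mapsto(sa,h).
$$
Now $(sa,h)\in\Gamma$ if, and only if, $a\in J'$ and $h=-am$. By \eqref{eq:M}, the kernel of $B\to A_1$ is therefore isomorphic to $M$.

On $U$, the module $A_1$ is the cokernel of the injective endomorphism $s$ of $A|_U$. So $A_1$ is extendable, with class zero, and $\dim A_1=\dim A-1$. By induction, there is a surjection $R_1\to A_1$ as in the statement. Let $R=B\times_{A_1}R_1$. This is a finite local $Q$-algebra which maps onto $B$, and hence onto $A$, with kernel of finite length. The exact sequence $0\to M\to R\to R_1\to0$ shows that $\op{pd}_QR<\infty$.
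\qed\end{pf}

\section{Proofs}

\subsubsection*{Proof of Theorem~\ref{T:main}}

Let $\mathcal N=k[x_1,x_2,x_3]$ and $S=\mathcal N/(x_1,x_2,x_3)^6$. The minimal graded resolution of $S$ has the form
\begin{equation}\label{eq:res}
0\to\mathcal N^{21}\xrightarrow{\ \varphi\ }\mathcal N^{48}\xrightarrow{\ \psi\ }\mathcal N^{28}\xrightarrow{\ \varepsilon\ }\mathcal N,
\end{equation}
where $\varphi$ and $\psi$ are matrices of linear forms. It is split exact at every point $x\neq0$.

Let $\mathcal Q\subset\mathcal N[u_1,u_2,u_3]$ be the $k$-algebra generated by the nine products $x_iu_j$. Then $X=\op{Spec}\mathcal Q$ is the variety of $3\times3$ matrices of rank at most one. It is normal and Gorenstein of dimension five, and smooth away from the origin $o$ (see \cite[\S7.3]{BH}). The substitution $u=(1,0,1)$ defines a surjection $\mathcal Q\to\mathcal N$. Let $\pr$ be its kernel and $\Lambda\iso\mathbb A^3$ the corresponding subvariety of $X$. We will lift \eqref{eq:res} to an acyclic complex over $\mathcal Q$ which resolves an ideal of height only two.

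\emph{Step 1: lifting $\varphi$ and $\psi$.}
Let $\alpha(u)$ and $\beta(u)$ be the block diagonal $48\times48$ matrices made up of $24$ copies of
$$
\begin{pmatrix}u_1&u_2\\u_2&u_3\end{pmatrix}
\qquad\text{and}\qquad
\begin{pmatrix}u_3&-u_2\\-u_2&u_1\end{pmatrix}
$$
respectively. Their product is the scalar $\gamma=u_1u_3-u_2^2$, and both are the identity at $u=(1,0,1)$. For $u\neq0$, the kernel of $\alpha(u)$ is zero if $\gamma(u)\neq0$, and has dimension $24$ if $\gamma(u)=0$.

Given subspaces $V_1$ and $V_2$ of $k^{48}$ of dimensions $21$ and $24$, the set of $h\in\op{GL}_{48}(k)$ with $hV_1\cap V_2\neq0$ has codimension $48-21-24+1=4$. The pairs $(x,u)\in\mathbb P^2\times\mathbb P^2$ with $\gamma(u)=0$ form a variety of dimension three. So for general $h$, the image of $h\varphi(x)$ meets $\ker\alpha(u)$ trivially for all $x\neq0$ and $u\neq0$. Replacing $\varphi$ by $h\varphi$ and $\psi$ by $\psi h^{-1}$, we may assume that $h=1$. Put
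$$
\Phi=\alpha(u)\varphi(x)\qquad\text{and}\qquad\Psi_0=\psi(x)\beta(u).
$$
The entries of these matrices are bilinear in $x$ and $u$, so they lie in $\mathcal Q$. The matrices restrict to $\varphi$ and $\psi$ on $\Lambda$, and $\Psi_0\Phi=\gamma\psi\varphi=0$. By our choice, $\Phi$ has rank $21$ at every point of $X\setminus\{o\}$. Hence $E=\op{coker}\Phi$ is locally free of rank $27$ on $X\setminus\{o\}$, with trivial determinant. We view $\Psi_0$ as an element of $\mathcal H=\Hom_{\mathcal Q}(E,\mathcal Q^{28})$.

\emph{Step 2: perturbing $\Psi_0$ away from $\Lambda$.}
Let $W\subset\pr\mathcal H$ be the $k$-span of the products $ab\eta$, where $a$ and $\eta$ run through finite generating sets of $\pr$ and $\mathcal H$, and $b$ is $1$ or one of the $x_iu_j$. For each closed point $z$ of $X\setminus\Lambda$, the space $W$ maps onto $\mathcal H/\maxim_z^2\mathcal H$. Thus, as $\Theta$ varies in $W$, the map $\Psi=\Psi_0+\Theta$ takes all possible $1$-jets at $z$.

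Trivialize $E$ near $z$, so that $\Psi$ becomes a map to the space of $28\times27$ matrices. In that space, the matrices of rank at most $25$ have codimension $6$. Away from them, the maximal minors define the smooth variety $\Sigma$ of matrices of rank $26$, which has codimension $2$. The linear maps $k^5\to k^2$ which are not surjective have codimension $4$. So the $1$-jets at $z$ which have a value of rank at most $25$, or which meet $\Sigma$ non-transversally, have codimension $6$. This exceeds $\dim X$, so for general $\Theta$ no such jet occurs at any point of $X\setminus\Lambda$. Fix such a $\Theta$.

Since $\Theta\in\pr\mathcal H$, the restriction of $\Psi$ to $\Lambda$ is still $\psi$, which has rank $27$ at every point other than $o$. Consequently, the subscheme $V$ of $X\setminus\{o\}$ defined by the maximal minors of $\Psi\colon E\to\OO^{28}$ is disjoint from $\Lambda$, and is either empty or smooth of pure dimension three.

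\emph{Step 3: lifting $\varepsilon$.}
As $\det E$ is trivial on $X\setminus\{o\}$, the signed maximal minors of $\Psi$ define a map $\sigma\colon\OO^{28}\to\OO$ there, with $\sigma\Psi=0$. It extends over $o$ because $X$ is normal. We get a complex
$$
F\colon\qquad0\to\mathcal Q^{21}\xrightarrow{\ \Phi\ }\mathcal Q^{48}\xrightarrow{\ \Psi\ }\mathcal Q^{28}\xrightarrow{\ \sigma\ }\mathcal Q.
$$
By the Hilbert-Burch Theorem, $F$ resolves $\OO_V$ on $X\setminus\{o\}$. Its higher homology thus has finite length. Since $F$ has length three and $\mathcal Q$ has depth five at $o$, the Acyclicity Lemma \cite{PS} shows that $F$ is acyclic.

On $\Lambda\setminus\{o\}$, each of $\sigma|_\Lambda$ and $\varepsilon$ induces an isomorphism from the line bundle $\op{coker}\psi$ onto $\OO$. They therefore differ by an invertible function on $\mathbb A^3\setminus\{0\}$, that is to say, by a non-zero constant. Hence $F\tensor_{\mathcal Q}\mathcal N$ is isomorphic to \eqref{eq:res}. In particular, all differentials of $F$ vanish at $o$.

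\emph{Step 4: the ring.}
Let $Q$, $N$ and $R$ be the localizations at $o$ of $\mathcal Q$, $\mathcal N$ and $H_0(F)$. By Step 3, $R$ is a non-zero quotient ring of $Q$ with
$$
\op{pd}_QR=3,\qquad N\tensor_QR\iso S,\qquad\tor QjNR=0\quad(j\geq1).
$$
The Auslander-Buchsbaum formula gives $\op{depth}R=2$. In particular, $o$ is not an isolated point of the support $V\cup\{o\}$ of $H_0(F)$. By Step 2, $R$ has dimension three and is regular on its punctured spectrum. It is therefore normal by Serre's criterion, hence a domain, and it is not \CM. The assertions about $S$ and its Matlis dual follow from Lemma~\ref{L:bc} with $g=2$.
\qed

A surjection $R\to S$ of local rings is \emph{quasi-Gorenstein}, in the sense of Avramov and Foxby \cite{AF}, if $S$ has finite G-dimension over $R$ and $\RHom_R(S,R)$ is a shift of $S$. When $\op{pd}_RS$ is finite, $R$ is \CM\ if $S$ is. Without that assumption, not even a bound on the defect survives.

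\begin{cor}
For every $m\geq1$, there is a quasi-Gorenstein surjection from an excellent normal local domain of dimension $3m$ and depth $2m$ onto an Artinian ring.
\end{cor}
\begin{pf}
Take the $m$-th tensor powers over $k$ of $\mathcal Q$, $\mathcal N$ and $F$, and localize at the origin. Over an algebraically closed field, products of normal varieties are normal and products of Gorenstein varieties are Gorenstein. The K\"unneth formula gives the remaining hypotheses of Lemma~\ref{L:bc}, with $g=2m$.
\qed\end{pf}

\subsubsection*{Proof of Theorem~\ref{T:qci}}

Write $A=P/\mathfrak a$ with $P$ a regular local ring. After adjoining a variable, we may assume that $\mathfrak a\neq0$. Let $\mathbf x=(x_1,\dots,x_c)$ be a regular system of parameters of $P$, and let $k$ be the residue field. Let $\mathbf y=(y_{ij})$ be a $c\times c$ matrix of variables, and let $P'$ be the localization of $P[\mathbf y]$ at $(\mathbf x,\mathbf y)$. Put
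$$
f_i=\sum_jy_{ij}x_j\qquad\text{and}\qquad Q=P'/(f_1,\dots,f_c).
$$
Where $x_j$ is invertible, the equations $f_i=0$ just eliminate the variables $y_{1j},\dots,y_{cj}$. So $Q$ is regular outside $V(\mathbf x)$, and has codimension $c$ in $P'$ there. As $V(\mathbf x)$ also has codimension $c$ in $P'$, the sequence $\mathbf f$ is regular, and $Q$ is a complete intersection of dimension $c^2$. The ring $N=Q/\mathbf xQ=k[\mathbf y]_{(\mathbf y)}$ is regular of the same dimension, and hence is a totally reflexive $Q$-module.

The support of $P=Q/\mathbf yQ$ meets $V(\mathbf x)$ only in the closed point. Its remaining points are regular points of $Q$, so $P$ is perfect on the punctured spectrum $U$ of $Q$. Now $A$ has a finite resolution by free $P$-modules, and the alternating sum of their ranks is zero because $\mathfrak a\neq0$. Therefore $A|_U$ is perfect, with class zero in $K_0(U)$.

Let $R\to A$ be given by Theorem~\ref{T:alg}, and put $I=\mathbf xR$. Since $A/\mathbf xA=k$ and the kernel of $R\to A$ has finite length, $I$ is $\maxim$-primary. By \eqref{eq:ind}, we have $\tor QjNR=0$ for $j\geq1$. Lemma~\ref{L:bc} with $g=0$ shows that $R/I$ has G-dimension zero and that $R$ has depth zero. So $I$ has grade zero, whereas its height is $\dim R=\dim A$.

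It remains to compute the Koszul homology. As $\mathbf x$ and $\mathbf f$ are both $P'$-regular, there are isomorphisms of graded algebras
$$
H_\bullet(\mathbf x;Q)\iso\tor{P'}\bullet NQ\iso H_\bullet(\mathbf f;N)={\textstyle\bigwedge_N^\bullet}N^c,
$$
the last because $\mathbf fN=0$. Each $H_j(\mathbf x;Q)$ is thus a free $N$-module, and has no higher Tor with $R$ over $Q$. It follows that the natural map of algebras $H_\bullet(\mathbf x;Q)\tensor_QR\to H_\bullet(\mathbf x;R)$ is bijective. Hence $H_\bullet(\mathbf x;R)$ is the exterior algebra on $(R/I)^c$, as required.
\qed

For $A=k[[x_1,x_2]]/(x_2)$, we obtain a two-generated quasi-complete intersection ideal of grade zero and height one. One generator does not suffice. Indeed, suppose $xR$ were such an ideal. After localizing, we may assume that $R$ has dimension one and that $x$ is a parameter. The annihilator of $x$ is then isomorphic to $R/xR$, so that the multiplicity $e(x;R)=\ell(R/xR)-\ell(\op{Ann}_R(x))$ is zero, which is absurd. We do not know whether an excellent domain can have a quasi-complete intersection ideal whose grade and height differ.

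\subsubsection*{Proof of Theorem~\ref{T:plus}}

Let $D=k[[x_1,\dots,x_d]]$, and write $D=\bigoplus_{a\in\mathbb Z/d}D_a$ according to degree modulo $d$, so that $R=D_0$. The ring $R$ is a non-regular Gorenstein ring with an isolated singularity (see \cite{GW}), and each $D_a$ is a maximal \CM\ $R$-module. On the punctured spectrum $U$ of $R$, the module $D_1$ is a line bundle $\mathcal L$ generated by $x_1,\dots,x_d$, and $D_a|_U=\mathcal L^a$. As the modules involved are reflexive, $\Hom_R(D_a,D_b)\iso D_{b-a}$. In particular, $D^*\iso D$, and $\Hom_R(D,D)$ is maximal \CM. Since $D$ has depth $d$ and is locally free on $U$, we get
\begin{equation}\label{eq:ext}
\ext RjDD\iso H^j(U,\Hom_R(D,D)|_U)=0\qquad(1\leq j\leq d-2).
\end{equation}

Let $T$ be a totally acyclic complex with cokernels $X_n=\op{coker}(T_{n+1}\to T_n)$ such that $X_0=D$. Then $\dots\to T_{-2}^*\to T_{-1}^*$ is a free resolution of $D^*\iso D$. So \eqref{eq:ext} says that
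\begin{equation}\label{eq:gap}
H_n(T\tensor_RD)=0\qquad(1-d\leq n\leq-2).
\end{equation}

Put $\nu=[\mathcal L^{-1}]-1\in K_0(U)$. The Koszul complex of the generating sections $x_1,\dots,x_d$ of $\mathcal L$ gives $\nu^d=0$. Since $(1+\nu)^d=1$, the class $\nu$ is killed by the sum of $d$ and a nilpotent element, and hence by a power of $d$. Each $[\mathcal L^a]-1$ is a multiple of $\nu$. Therefore the direct sum $D^r$ is extendable for some $r\geq1$, and then so is each $X_n^r$.

Take $n=-d-i$. Proposition~\ref{P:mod} gives an exact sequence
$$
0\to M\to Y\to X_n^r\to0
$$
with $M$ of finite length and $\op{pd}_RY<\infty$. If $M$ had finite projective dimension, then so would $X_n$ and $D$. Then $D$ would be free, and $R$ would be regular. So $\op{pd}_RM=\infty$. By \eqref{eq:ind}, for $j\geq1$ we have
$$
\tor RjDM\iso\tor R{j+1}D{X_n^r}\iso H_{n+j+1}(T\tensor_RD)^r,
$$
and by \eqref{eq:gap} this is zero for $i\leq j\leq i+d-3$.

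Finally, $R^+=D^+$ is flat over the regular ring $D$ by \cite{HH}, and $R^{1/p^e}$ is an $R$-module summand of the free $D$-module $D^{1/p^e}$. So the same vanishing holds with $R^+$ or $R^{1/p^e}$ in place of $D$.
\qed

\end{document}
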